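# Permutations of ℤᵈ with restricted movement have a unique measure of maximal entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schmidt and Strasser proved that the shift of permutations of $\mathbb Z^d$ with displacements in a finite non-collinear set is topologically mixing. We prove that it has a unique measure of maximal entropy, that this measure has full support and trivial tail, and that periodic points equidistribute towards it. We also prove that there is exactly one ergodic Gibbs measure of each interior slope. The results include the dimer model on $\mathbb Z^d$ for every $d\ge2$.

## 1. Introduction

For a finite set $A\subset\mathbb Z^d$, let $\Omega_A$ be the shift of finite type consisting of all $\omega\in A^{\mathbb Z^d}$ for which $x\mapsto x+\omega_x$ is a permutation.

### Previous results

Schmidt and Strasser [SS, §5] proved that $\Omega_A$ has positive entropy when $|A|\ge3$. Their main theorem for $d\ge2$ says that, for $|A|\ge 2$, it is topologically mixing exactly when $A$ is not contained in a line. For $A=\{0,e_1,e_2\}$ they showed that periodic points are dense and give the entropy along special subgroups. Their Problems 6.3 ask whether this example has a unique measure of maximal entropy, and whether its properties extend to all mixing $\Omega_A$.

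The best related results known to me are these.

- Elimelech [E] identified $\Omega_A$ with a dimer model. He computed the entropy and the periodic growth rate for $\{0,e_1,e_2\}$ and $\{\pm e_1,\pm e_2\}$.
- For periodic **planar** bipartite graphs, ergodic Gibbs measures were classified by Sheffield [S] and Kenyon–Okounkov–Sheffield [KOS]. This gives uniqueness in the planar examples.
- For dimers on $\mathbb Z^3$, Chandgotia, Sheffield and Wolfram [CSW] proved a patching theorem, strict concavity of the entropy at interior slopes, and existence of an ergodic Gibbs measure of each slope. They left uniqueness open.
- Csikvári [C] proved convergence of the perfect matching entropy along locally convergent transitive bipartite graphs. Li and Schmidt [LS] list equality of the entropy and the periodic growth rate of $\Omega_A$ as open, even for $\mathbb Z^2$.

### New results

**Theorem A.** *Let $A\subset\mathbb Z^d$ be finite and not contained in a line.*

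1. *$\Omega_A$ has a unique measure of maximal entropy $\mu_A$.*
2. *$\mu_A$ has full support and trivial tail σ-algebra. In particular it is mixing.*
3. *Let $\Gamma$ run through finite-index subgroups whose shortest nonzero vector tends to infinity. Then*
$$\frac{\log|\mathrm{Fix}_\Gamma(\Omega_A)|}{[\mathbb Z^d:\Gamma]}\to h(\Omega_A),$$
*and the uniform measure on $\mathrm{Fix}_\Gamma(\Omega_A)$ converges to $\mu_A$. In particular periodic points are dense.*

Part 2 strengthens the mixing theorem of [SS] under the same hypothesis. The growth rate in part 3 follows quickly from Csikvári's method. The main new content is parts 1 and 2 and the equidistribution.

Now fix weights $w:A\to(0,\infty)$. The *slope* of an invariant measure $\mu$ is $\int\omega_0\,d\mu$. It is *interior* if it lies in the interior of $\operatorname{conv}A$. An *equilibrium state* is an invariant measure maximizing $h(\mu)+\int\log w(\omega_0)\,d\mu$. The maximum is the pressure $\mathsf P$.

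**Theorem B.** *Let $d\ge2$ and let $A-A$ generate $\mathbb Z^d$. For any positive weights and any interior $s$, there is exactly one ergodic Gibbs measure of slope $s$. It has full support and trivial tail.*

Dimers on $\mathbb Z^d$ are the case $A=\{\pm e_i-e_1\}$ in the even sublattice. So Theorem B settles the uniqueness question of [CSW] at interior slopes, in every dimension. Both theorems rest on the following.

**Theorem C.** *Under the hypotheses of Theorem B, an ergodic equilibrium state with interior slope is the only equilibrium state. It has full support and trivial tail.*

We use the path swapping idea of [S] and [CSW]. The planar proof excludes infinite paths in the union of two matchings, whereas ours allows them. Unique factorization of polynomials shows that two distinct phases would be exchanged by swapping a single path. Swapping a long segment of that path then creates a large droplet of one phase inside the other with boundary of bounded size. This is impossible for $d\ge2$.

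## 2. Preliminaries

Unless stated otherwise, $d\ge2$ and $A-A$ generates $\mathbb Z^d$. Let $|\cdot|$ be the maximum norm, $\Lambda_n=\{x\in\mathbb Z^d:|x|\le n\}$ and $R=\max_{a\in A}|a|$.

Let $G$ be the connected bipartite graph on a black and a white copy of $\mathbb Z^d$, with an edge of weight $w(a)$ from black $x$ to white $x+a$ for each $a\in A$. Write $e^\bullet,e^\circ$ for the black and white ends of an edge $e$. Then $\Omega=\Omega_A$ is the set of perfect matchings of $G$, and $\pi_M$ denotes the permutation given by $M$. Restricting a matching to a set of sites means keeping the edges with black end in that set. For a local function $f$, let $f_x$ be its translate to $x$.

A *finite modification* is a map $M\mapsto M\triangle F$ with $F$ finite, or a pair of such maps. A measure on a space of matchings, or of pairs of matchings, is *conformal* if finite modifications within that space multiply it by the weight of the added edges divided by the weight of the removed edges. A *Gibbs measure* is a conformal probability measure on $\Omega$ or $\Omega^2$. This is equivalent to the usual DLR definition. Gibbs measures are Markov fields of range $2R$. A *pure state* is a Gibbs measure with trivial tail.

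We use two standard facts.

**(G1)** (Lanford–Ruelle; [R, Theorem 4.2].) Equilibrium states of a finite-range potential on a shift of finite type are Gibbs. This applies to $\Omega$, and to $\Omega^2$, whose pressure is $2\mathsf P$.

**(G2)** ([G, Chapter 7].) Let $\xi_M$ be the limit of the Gibbs distributions in $\Lambda_n$ with boundary condition $M$. Under any Gibbs measure, $\xi_M$ exists almost surely, is pure, and is the conditional law given the tail.

In particular, distinct pure states are mutually singular. On $\Omega^2$ the corresponding limit is $\xi_M\times\xi_N$, so products of pure states are pure. By reverse martingale convergence, in a pure state every integrable $f$ satisfies
$$\sup\{|\operatorname{Cov}(f,f')|:\ |f'|\le1,\ f'\text{ depends only on sites outside }\Lambda_n\}\to0. \tag{2.1}$$

## 3. Flat matchings

In this section $d=1$ is allowed unless excluded. The combination of Hall's condition and isoperimetry, here and in §8, is in the spirit of the patching theorem of [CSW].

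Fix an interior $s$ and write $s=\sum_a p_aa$, where $\sum_a p_a=1$ and $p_*=\min_a p_a>0$. Call a perfect matching *flat with slope $s$* if
$$\lim_{k\to\infty}\limsup_{n\to\infty}\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\Big|\frac1{|\Lambda_k|}\sum_{y\in x+\Lambda_k}(\omega_y-s)\Big|=0 .$$
By the ergodic theorems, an ergodic measure of slope $s$ is carried by such matchings.

Let $\pi$ be the permutation of a perfect matching and $S$ a set of black sites. Put $\ell=|(S+A)\setminus\pi S|$. Let $\partial S$ be the set of white sites with neighbours both in $S$ and outside $S$. If exactly one of two nearest neighbours in $\mathbb Z^d$ lies in $S$, there is a point of $\partial S$ within bounded distance. So the usual isoperimetric inequalities apply to $\partial S$.

For $\chi:\mathbb Z^d\to[0,1]$ put $\Delta_\chi(x)=\chi(\pi x)-\sum_ap_a\chi(x+a)$. We have $1_{S+A}(y)-\sum_ap_a1_S(y-a)\ge p_*1_{\partial S}(y)$. Summing against a finitely supported $\chi$ gives
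$$p_*\sum_{y\in\partial S}\chi(y)\le\ell+\sum_{x\in S}\Delta_\chi(x)=\ell-\sum_{x\notin S}\Delta_\chi(x). \tag{3.1}$$

**Lower bound (L).** *Let $d\ge2$. If $\ell<\infty$ and both $S$ and $S^c$ are infinite, then $|\partial S\cap\Lambda_n|\ge cn^{d-1}$ for large $n$.*

Let $T$ be $S$ or $S^c$, and put $V(n)=|T\cap\Lambda_n|$. Isoperimetry for $T\cap\Lambda_n$, together with (3.1) for $\chi=1_{\Lambda_n}$, gives
$$V(n)^{1-1/d}\le C\big(\ell+V(n+2R)-V(n-2R)\big).$$
Once $V(n)$ is positive and large enough to absorb $\ell$, we get $V(n+4R)\ge V(n)+cV(n)^{1-1/d}$. Hence $V(n)\ge c'n^d$ for both choices of $T$. The relative isoperimetric inequality in a cube proves (L).

With $\ell=0$ this argument is local and its constants are uniform. It therefore also proves:

**(L′)** *Let $d\ge2$ and $z\in\partial S$. Suppose a matching covers all vertices in $z+\Lambda_n$ and matches every point of $(S+A)\cap(z+\Lambda_n)$ into $S$. Then $|\partial S\cap(z+\Lambda_n)|\ge cn^{d-1}$, with $c>0$ depending only on $A$ and $p$.*

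**Upper bound (U).** *Let $\pi$ be flat with slope $s$. Let $\chi=\psi(\cdot/n)$, where $\psi$ is smooth and $\nabla\psi$ has compact support. For any sets $S_n$ we have $\sum_{S_n}\Delta_\chi=O(n^{d-1})$. The sum is $o(n^{d-1})$ if $|\partial S_n\cap nK|=o(n^d)$ for every compact $K\subset\{\nabla\psi\neq0\}$.*

Indeed, $\Delta_\chi$ is supported on $O(n^d)$ sites, and
$$\Delta_\chi(x)=n^{-1}\nabla\psi(x/n)\cdot(\omega_x-s)+O(n^{-2}).$$
Under the extra hypothesis, any fixed translation changes $1_{S_n}\nabla\psi(\cdot/n)$ by $o(n^d)$ in $\ell^1$. So we may replace $\omega_x-s$ by its average over $x+\Lambda_k$, and flatness gives the claim.

**Lemma 1.** *Let $\pi$ be flat with interior slope.*

*(a) If $d\ge2$ and $\ell<\infty$, then $S$ is finite or cofinite.*

*(b) If $\ell=0$, then $S=\varnothing$ or $S=\mathbb Z^d$.*

*Proof.* Take $0\le\psi\le1$ with compact support and equal to $1$ on $[-1,1]^d$. By (3.1) and (U), $|\partial S\cap\Lambda_n|=O(n^{d-1})$. A second application gives $p_*|\partial S\cap\Lambda_n|\le\ell+o(n^{d-1})$. With (L), this proves (a). It also proves (b) for $d=1$. For $d\ge2$, part (a) and (3.1), with $\chi=1_{\Lambda_n}$ and $n$ large, give $\partial S=\varnothing$. ∎

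**Lemma 2.** *Let $d\ge2$, let $M$ be flat with interior slope, and let $Q$ be a finite subset of some perfect matching. Then some finite modification of $M$ is a perfect matching containing $Q$. Consequently, under an ergodic Gibbs measure with interior slope, $\xi_M$ almost surely has full support.*

*Proof.* Among matchings $N\supset Q$ with $N\triangle M$ finite, choose one with the fewest uncovered vertices. It leaves equally many black and white vertices uncovered. Suppose it misses black $u$ and white $v$.

Let $G'$ be $G$ without the vertices of $Q$. In $G'$, let $S$ be the black vertices reachable from $u$ by $N$-alternating paths, and $T$ the white vertices reachable from $v$. There is no augmenting path. Hence $N$ matches the $G'$-neighbours of $S$ onto $S\setminus\{u\}$ and those of $T$ onto $T\setminus\{v\}$, and no edge joins $S$ to $T$.

Since $G'$ has a perfect matching, $S$ and $T$ are infinite. Thus $S$ is infinite and co-infinite, while $(S+A)\setminus\pi_MS$ is finite. This contradicts Lemma 1(a). The last assertion follows from conformality. ∎

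## 4. Swapping

In §§4–6, $\mu_1$ and $\mu_2$ are ergodic equilibrium states, possibly equal, and at least one has interior slope. Let $(M,N)$ have law $\mu_1\times\mu_2$, and put $\xi=\xi_M$ and $\eta=\xi_N$. These are independent random pure states with invariant ergodic laws. We shall prove that $\xi=\eta$ almost surely.

The components of the multigraph $U=M+N$ are double edges, cycles and bi-infinite paths. Orient $M$ from black to white and $N$ from white to black. A pair with sum $U$ is then an orientation of each cycle and path. *Swapping* a component means reversing it. Write $\xi*\eta$ for the law of the sum of independent samples from $\xi$ and $\eta$.

**Lemma 3.** *Let $\xi,\eta,\alpha,\beta$ be probability measures on matchings of $G$, not necessarily perfect. Suppose $\xi$ or $\eta$ gives every edge positive probability. If $\alpha*\beta=\xi*\eta$, then $(\alpha,\beta)$ is $(\xi,\eta)$ or $(\eta,\xi)$.*

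*Proof.* Say $\xi$ charges every edge. For a finite connected edge set $F$, let
$$g_\xi(z)=\int\prod_{e\in F\cap M}z_e\,d\xi(M).$$
This polynomial has degree exactly one in each variable.

A nontrivial factorization would split the variables into two classes. Choose adjacent edges $e,e'$ in different classes. The factorization gives $\partial_e\partial_{e'}g_\xi\neq0$, although no matching contains both edges. So $g_\xi$ is irreducible.

Since $g_\xi g_\eta=g_\alpha g_\beta$, it divides one factor on the right, say $g_\alpha$. Comparing degrees and values at $(1,\dots,1)$ gives $g_\alpha=g_\xi$, and then $g_\beta=g_\eta$. Let $F$ exhaust $G$ along a subsequence on which the same alternative holds. ∎

The next lemma is a form of the known relation between the tail and the zero-entropy factor of a Markov field; compare [HS].

**Lemma 4.** *Let $X,X'$ be jointly stationary random elements of $\Omega^2$, each with a Gibbs law. Let $f$ be local with $f(X)=f(X')$ almost surely. Then the conditional expectations $a,a'$ of this variable, given the tails of $X$ and of $X'$, are equal.*

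*Proof.* Assume $|f|\le1$ and fix $\varepsilon>0$. Choose $r$ so that $f$ depends only on $\Lambda_r$ and
$$\|\mathbb E[f\mid X\text{ off }B]-a\|_2\le\varepsilon$$
for all finite $B\supset\Lambda_r$, and likewise for $X'$.

Fix a large $k$. For large $n$, choose a union $B\subset\Lambda_n$ of cubes of side $k$, more than $2R$ apart, such that $I=\{x:x+\Lambda_r\subset B\}$ contains half of $\Lambda_n$. For $x\in I$ put
$$Y_x=f_x-\mathbb E[f_x\mid X\text{ off }B],\qquad t_x=\mathbb E[f_x\mid X'\text{ off }\Lambda_n].$$
Then $|\mathbb E[t_xY_x]-\mathbb E[a'(f-a)]|\le3\varepsilon$.

By the Markov property, the vector $t$ takes at most $\exp(Cn^{d-1})$ values. For each fixed value, given $X$ off $B$, the sum $\sum_It_xY_x$ is a sum of independent centred contributions from the cubes, each bounded by $2k^d$. Hoeffding's inequality and a union bound give
$$\mathbb E\max_t\Big|\sum_{x\in I}t_xY_x\Big|=O_k(n^{d-1/2}).$$
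Letting $n\to\infty$ and then $\varepsilon\to0$ gives $\mathbb E[a'(f-a)]=0$, that is, $\mathbb E a'^2=\mathbb E aa'$. By symmetry $\mathbb Ea^2=\mathbb Eaa'$, so $a=a'$. ∎

**Lemma 5.** *For almost every $(\xi,\eta)$, under*
$$\rho=\tfrac12(\xi\times\eta+\eta\times\xi)$$
*the orientations of the components are independent and uniform given $U$.*

*Proof.* Obtain $(M',N')$ from $(M,N)$ by swapping each component independently with probability $1/2$.

Given $U$ on $\Lambda_n$, a pair on $\Lambda_n$ is determined by the orientations of the cycles contained there and of $O(n^{d-1})$ path pieces. For $(M',N')$ the cycle orientations are uniform. So its entropy per site is at least that of $(M,N)$. The weight depends only on $U$. Hence the law of $(M',N')$ is an equilibrium state, and is Gibbs by (G1).

Put $\xi'=\xi_{M'}$ and $\eta'=\xi_{N'}$. Lemma 4, applied to local functions of $U$, gives $\xi'*\eta'=\xi*\eta$. By Lemmas 2 and 3, $\{\xi',\eta'\}=\{\xi,\eta\}$.

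Condition on this unordered pair. Since it is a function of $(\xi',\eta')$, the conditional law of $(M',N')$ is a mixture of $\xi\times\eta$ and $\eta\times\xi$. Since it is a function of $(M,N)$, that law still has independent uniform orientations given $U$. In particular the law is symmetric, so it equals $\rho$. ∎

Suppose $\xi\ne\eta$. Call a component *pivotal* if swapping it gives a pair $(M^*,N^*)$ with $(\xi_{M^*},\xi_{N^*})=(\xi_N,\xi_M)$. Swapping the component through a fixed vertex preserves $\rho$. Therefore, under $\xi\times\eta$ restricted to the event that this component is pivotal,
$$\text{the law of }M^*\text{ is at most }\eta. \tag{4.1}$$

**Lemma 6.** *For almost every $(\xi,\eta)$ with $\xi\neq\eta$, a pivotal component exists with positive $\xi\times\eta$-probability. Almost surely every pivotal component has positive lower density along $(\Lambda_n)$.*

*Proof.* Under $\rho$, given $U$, the value of $(\xi_M,\xi_N)$ is a function of independent fair bits, and it changes when all bits are reversed. If no single reversal changed it, the zero–one law would make it constant. So pivotal components occur under $\rho$, and by symmetry under $\xi\times\eta$.

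Let $f$ be the indicator of a cylinder, and put $\delta_x=\xi(f_x)-\eta(f_x)$. The averages
$$\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\delta_x\big(f_x(M)-\xi(f_x)\big)$$
converge almost surely by the ergodic theorem. They tend to zero in $L^2$ by (2.1) and stationarity, so the limit is zero. The same holds with $f_x(N)-\eta(f_x)$ in the bracket. By (4.1) it holds with $f_x(M^*)-\eta(f_x)$ for every pivotal component. Subtracting,
$$\lim_n\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\delta_x\big(f_x(M)-f_x(M^*)\big)=\lim_n\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\delta_x^2 .$$
The right side is almost surely positive on $\{\delta_0\neq0\}$, and some cylinder has $\delta_0\ne0$. The summand on the left vanishes unless $x$ is within bounded distance of the swapped component. ∎

## 5. Cutting a path

**Lemma 7.** *Suppose two elements of $\Omega^2$ have sums differing on finitely many edges, and agree outside finitely many edges and finitely many components. Then they are connected by finitely many single-component swaps and a finite modification.*

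*Proof.* Choose a finite vertex set $K$ that contains the ends of the exceptional edges and meets the exceptional components. After $K$ is removed, the two sums coincide and have finitely many half-infinite components, which we call rays. Each of the two sums joins these rays in pairs.

The union of two pairings is bipartite. So we can label the rays "in" and "out" in such a way that both pairings join opposite labels. In both configurations, orient the infinite components meeting $K$ according to these labels. The resulting configurations differ on finitely many edges. ∎

For black $u$ and white $v$, let $\Omega^{uv}$ be the set of perfect matchings of $G-u-v$ that are finite modifications of elements of $\Omega$. A Gibbs measure $\xi$ determines a σ-finite measure $\xi^{uv}$ on $\Omega^{uv}$ such that $\xi+\xi^{uv}$ is conformal on $\Omega\sqcup\Omega^{uv}$. To construct it, partition $\Omega^{uv}$ into countably many Borel pieces, each carried into $\Omega$ by a fixed finite modification, and pull back $\xi$ with the corresponding weight ratio. Conformality of $\xi$ makes the result independent of these choices.

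Let $e,g$ be vertex-disjoint edges. Let $E_{eg}$ be the event that they lie on the same infinite path, with $e$ before $g$. On $E_{eg}$, delete $e$ and $g$ and reverse the segment between them. Both ends of $e$ become sinks and both ends of $g$ become sources. The result is therefore a pair
$$(\hat M,\hat N)\in\Omega^{e^\bullet g^\circ}\times\Omega^{g^\bullet e^\circ}.$$

**Lemma 8.** *Let $(\xi,\eta)$ satisfy the conclusion of Lemma 5, and suppose $q=(\xi\times\eta)(E_{eg})>0$. Then $\xi^{e^\bullet g^\circ}$ and $\eta^{g^\bullet e^\circ}$ have finite positive mass. Their normalizations $\alpha,\beta$ satisfy:*

*(a) Under $\xi\times\eta$ restricted to $E_{eg}$, the law of $\hat M$ is at most $2\alpha$.*

*(b) If $(M_1,N_1)$ has law $\alpha\times\beta$, the law of $M_1+N_1+e+g$ is at most $(2/q)\,\xi*\eta$.*

*Proof.* Put $\kappa=w(e)w(g)\,\xi^{e^\bullet g^\circ}\times\eta^{g^\bullet e^\circ}$. The cutting map is injective, is piecewise a finite modification, and divides the weight by $w(e)w(g)$. So the image of $(\xi\times\eta)|_{E_{eg}}$ is at most $\kappa$.

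For any $(M_1,N_1)\in\Omega^{e^\bullet g^\circ}\times\Omega^{g^\bullet e^\circ}$, the multigraph $M_1+N_1+e+g$ is 2-regular. Orient the components containing $e$ or $g$ by a fixed Borel rule, and keep all other orientations. This defines $\Psi(M_1,N_1)\in\Omega^2$. The map $\Psi$ is injective: after $e,g$ are removed, each affected path ends at a prescribed source or sink, which determines its original orientation.

Let $B$ be a Borel set carried into $\Omega^2$ by a fixed finite modification $\Theta$. By Lemma 7, $\Psi\Theta^{-1}$ is, on countably many Borel pieces of $\Theta B$, a composition of swaps and a finite modification. The measure $\rho$ is conformal and invariant under swaps. Let $J$ be the weight ratio of $\Psi\Theta^{-1}$, computed from the finitely many edges on which the sums differ. Then
$$\kappa(B)=\int_{\Theta B}J\,d(\xi\times\eta)\le2\int_{\Theta B}J\,d\rho=2\rho(\Psi B).$$
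Summing over pieces and using injectivity gives $\Psi_*\kappa\le2\rho$.

Thus the mass of $\kappa$ lies in $[q,2]$, so $q\,\alpha\times\beta\le\kappa\le2\,\alpha\times\beta$. Both assertions follow. ∎

It is essential that $\alpha$ depends only on $(\xi,e,g)$, and not on $\eta$.

Let $f$ be a local function of the sum. Let $Y$ be a finite set of sites $x$ for which $f_x$ does not involve $e$ or $g$. Apply (b) and Cauchy–Schwarz to $\sum_Y\pm\big(f_x-(\xi*\eta)(f_x)\big)$, with suitable signs. This gives
$$\sum_{x\in Y}\big|(\alpha*\beta)(f_x)-(\xi*\eta)(f_x)\big|\le\frac2q\Big(\sum_{x,x'\in Y}|\operatorname{Cov}_{\xi\times\eta}(f_x,f_{x'})|\Big)^{1/2}. \tag{5.1}$$

## 6. Proof of Theorem C

Suppose $\mathbb P(\xi\ne\eta)>0$. Write $\|\cdot\|_{y,r}\in[0,1]$ for the total variation distance between marginals on $y+\Lambda_r$.

Independently of $(M,N)$, choose independent uniform edges $e,m,g$ with black ends in $\Lambda_n$, and put $y=m^\bullet$. Let $q,\alpha,\beta$ be as in Lemma 8, with $q=0$ if $e$ and $g$ share a vertex.

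**Step 1: there is $c>0$ such that, for every $\varepsilon>0$ and all large $r$,**
$$\liminf_{n\to\infty}\mathbb P\big(\xi\neq\eta,\ q\ge c,\ \|\alpha-\eta\|_{y,r}\le\varepsilon\big)\ge c. \tag{6.1}$$

Consider the event that $\xi\ne\eta$ and that $e,m,g$ are vertex-disjoint and lie in this order on a pivotal path. The six orders are equally likely. So by Lemma 6 and Fatou's lemma, its probability is at least $4c$ for large $n$, for some $c>0$.

Fix $r$. When $m$ lies on an infinite path, take the smallest segment containing all edges of that path with black end in $y+\Lambda_r$. Its length is finite, with law independent of $n$. So it contains $e$ or $g$ with probability tending to zero. Removing this possibility leaves an event $H$ with $\mathbb P(H)\ge3c$ for large $n$. On $H$, the matching $\hat M$ agrees on $y+\Lambda_r$ with the matching $M^*$ obtained by swapping the whole path.

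With probability at least $2c$ we have $\mathbb P(H\mid\xi,\eta,e,m,g)\ge c$. In that case $\xi\neq\eta$ and $q\ge c$. Moreover, by Lemma 8(a) and (4.1), the marginals of $2\alpha$ and $\eta$ on $y+\Lambda_r$ dominate a common measure of mass $c$. Hence $\|\alpha-\eta\|_{y,r}\le1-c/2$.

Distinct pure states are mutually singular, so for large $r$,
$$\mathbb P\big(\xi\neq\eta,\ \|\xi-\eta\|_{y,r}\le1-c/4\big)\le c.$$
Thus, with probability at least $c$, we have $\xi\ne\eta$, $q\ge c$ and $\|\alpha-\xi\|_{y,r}>c/4$. It remains to show that
$$1_{\{q\ge c\}}\min\big(\|\alpha-\xi\|_{y,r},\|\alpha-\eta\|_{y,r}\big)\to0\quad\text{in probability}. \tag{6.2}$$

For this purpose only, set $(\alpha,\beta)=(\xi,\eta)$ on $\{q<c\}$. By (2.1), $\mathbb E|\operatorname{Cov}_{\xi\times\eta}(f_0,f_x)|\to0$ as $x\to\infty$. Apply (5.1) to $\Lambda_n$ with boundedly many sites removed. It shows that
$$(\alpha*\beta)(f_y)-(\xi*\eta)(f_y)\to0$$
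in probability, for every local $f$.

Translate $y$ to the origin. The translated quadruple $(\xi,\eta,\alpha,\beta)$ lies in a compact metric space, and the law of its first two coordinates does not depend on $n$. So every subsequential limit in law almost surely satisfies the hypotheses of Lemma 3. This proves (6.2), and hence (6.1).

**Step 2: $\xi$ and $\eta$ take finitely many values.**

The state $\eta$ has an invariant law and is independent of $(\xi,e,m,g)$, which determines $\alpha$ and $y$. By (6.1), there are therefore deterministic measures $\alpha_j$ and radii $r_j\to\infty$ with
$$\mathbb P\big(\|\alpha_j-\eta\|_{0,r_j}\le1/j\big)\ge c/2.$$
Every neighbourhood of a weak limit point of $(\alpha_j)$ then contains $\eta$ with probability at least $c/2$. So the law of $\eta$ has an atom. Being invariant and ergodic, it is carried by a finite orbit. Exchanging $\mu_1$ and $\mu_2$ gives the same for $\xi$.

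**Step 3: the contradiction.**

Fix $r$ so large that (6.1) holds with $\varepsilon=1/5$, and so that $\|\xi-\eta\|_{x,r-1}>1/2$ for all $x$ and all of the finitely many possible pairs $\xi\neq\eta$. For such a pair, and edges $e,g$ with $q\ge c$, define
$$Y_\xi=\{x:\|\alpha-\xi\|_{x,r}\le\tfrac15\},\qquad Y_\eta=\{x:\|\alpha-\eta\|_{x,r}\le\tfrac15\},$$
and let $Y_0$ be the rest of $\mathbb Z^d$. By (6.1), $|Y_\eta|$ is unbounded over these choices. However, the following three statements hold.

(i) *$Y_\xi$ and $Y_\eta$ are disjoint and not adjacent.* This follows from the choice of $r$.

(ii) *$Y_\eta$ is finite.* By construction, $\alpha$ is a countable sum of images, under fixed finite modifications, of measures absolutely continuous with respect to $\xi$. Their masses sum to one. So (2.1) gives $\|\alpha-\xi\|_{x,r}\to0$ as $x\to\infty$.

(iii) *$|Y_0|$ is bounded independently of $e,g$.* The pair $(\xi,\eta)$ has finitely many translates. By Lemma 3 and compactness, there are $\delta>0$ and finitely many local functions $f$, independent of $e,g$, such that each $x\in Y_0$ satisfies
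$$|(\alpha*\beta)(f_x)-(\xi*\eta)(f_x)|>\delta$$
for one of them. By periodicity and (2.1), the covariances in (5.1) tend to zero uniformly as $|x-x'|\to\infty$. So the right side of (5.1) is $o(|Y|)$ as $|Y|\to\infty$, uniformly in $Y$. This bounds $|Y_0|$.

Thus $Y_\eta$ is a finite set whose outer boundary lies in a set of bounded size. Since $d\ge2$, isoperimetry bounds $|Y_\eta|$, a contradiction.

Hence $\xi=\eta$ almost surely. Being independent, they are deterministic, so $\mu_1=\mu_2$ is pure. It has full support by Lemma 2. Ergodic components of equilibrium states are equilibrium states, so Theorem C follows. ∎

## 7. Proof of Theorem A

If $B$ lies in a subgroup $L\le\mathbb Z^d$, let $\Omega_B^L$ be the corresponding shift over $L$. Then $\Omega_B$ is a product of copies of $\Omega_B^L$, one for each coset. By subadditivity, the entropy of an invariant measure is at most the $L$-entropy of its marginal on $L$. Equality holds for independent copies. In particular $h(\Omega_B)=h(\Omega_B^L)$.

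**Lemma 9.** *Let $d\ge2$ and let $A-A$ generate $\mathbb Z^d$. Then $h(\Omega_{A\cap F})<h(\Omega_A)$ for every proper face $F$ of $\operatorname{conv}A$. Hence every measure of maximal entropy has interior slope.*

*Proof.* Put $h_0=h(\Omega_A)$, which is positive by [SS]. Suppose $F$ is a minimal proper face with $h(\Omega_{A\cap F})=h_0$. Put $B=A\cap F$, translate so that $0\in B$, and let $L\cong\mathbb Z^k$ be the group generated by $B$. Here $k\ge1$.

Let $\pi$ be drawn from an ergodic measure of maximal entropy on $\Omega^L_B$. By minimality, its slope is interior in $F$. Write $x\to x'$ if $\pi x'\in x+B$. By Lemma 1(b), this directed graph is almost surely strongly connected.

Fix $z\in L\setminus(B-B)$. Choose $r$ so that, with positive probability, $0$ and $z$ are joined in both directions within $\Lambda_r\subset L$. Call $x\in(2r+1)L$ *good* if $x$ and $x+z$ are so joined within $x+\Lambda_r$.

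Let $J\subset L$ be an independent Bernoulli set of density $\varepsilon$. Delete the edges $(x,\pi x)$ for $x\in J$. This creates black holes $J$ and white holes $I=\pi J$. Call a good $x$ *ready* if $J\cap(x+\Lambda_r)$ is $\{x\}$ or $\{x+z\}$.

At each ready $x$, independently with probability $\varepsilon$, move the black hole to the other of these two sites. Do this by switching along the alternating path given by the lexicographically first simple directed path in the block. Let $K$ be the set of $x$ where a move is made. Let $M$ be the resulting matching and $O$ its set of black holes.

The set $I$ is Bernoulli of density $\varepsilon$ and independent of $\pi$. The set $O$ has the same law as $I$, because given $\pi$ and the coins, $J\mapsto O$ acts on each block by an involution that preserves cardinality.

All entropies below are per site. Ready sites have density at least $c\varepsilon$ for small $\varepsilon$, so
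$$h(\pi,K\mid I)\ge h_0+c\varepsilon^2\log(1/\varepsilon).$$

Call a white hole *plain* if it is adjacent to a black hole and no other white hole lies within a large fixed distance. This can be read from $M$. Since $z\notin B-B$, a moved black hole is not adjacent to its original partner. So at a plain hole no move was made, and the deleted edge is visible.

The other white holes have density $O(\varepsilon^2)$. The pair $(\pi,K)$ is determined by $M$ and a bounded amount of information at each of them. Thus $h(\pi,K\mid M)\le C\varepsilon^2$. Since $I$ is a function of $M$,
$$h(M\mid I)\ge h_0+c\varepsilon^2\log(1/\varepsilon)-C\varepsilon^2>h_0$$
for small $\varepsilon$.

Choose $a\in A\setminus B$. It is not in the span of $L$. Form a stationary Markov chain $(M_j)_{j\in\mathbb Z}$ by sampling $M_{j+1}$ from the law of $M$ given $I=O(M_j)$. Place $M_j$ on $L+ja$, and join each black hole to the corresponding white hole in the next layer by the step $a$.

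This gives a measure on $\Omega_{B\cup\{a\}}^{L+\mathbb Za}$ that is invariant under a finite-index subgroup. Its entropy per site is $h(M\mid I)>h_0$, contradicting $B\cup\{a\}\subset A$.

Finally, a measure whose slope lies in a face $F$ is carried by $\Omega_{A\cap F}$. ∎

**Parts 1 and 2.** Translate so that $0\in A$. The group $L$ generated by $A$ has rank at least two. By Lemma 9 and Theorem C, $\Omega_A^L$ has a unique measure of maximal entropy $\nu$, which is pure and fully supported.

Let $\mu$ be any measure of maximal entropy on $\Omega_A$. Its marginal on each coset must be $\nu$. It is Gibbs, and its finite-volume conditional laws factor over the cosets. By (G2), each factor converges almost surely to $\nu$. So the conditional law of $\mu$ given the tail is the product of copies of $\nu$. Hence $\mu$ equals this product, and has trivial tail and full support.

**Part 3.** The counting argument follows [C] and uses an inequality of Heilmann and Lieb [HL]. Put $n=[\mathbb Z^d:\Gamma]$, and let
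$$Z(t)=\sum_M t^{\#\text{uncovered vertices}},$$
summed over all matchings of $G/\Gamma$. Then $Z(0)=|\mathrm{Fix}_\Gamma(\Omega_A)|$. Subscripts will denote deleted vertices.

For adjacent black $u$ and white $v$, and $t>0$,
$$Z_uZ_v\le ZZ_{uv}\le Z^2.$$
For the first inequality, take $M$ avoiding $u$ and $N$ avoiding $v$, and swap the path starting at $u$. This path enters white vertices along $N$, so it misses $v$. The map is injective and preserves the weight, and the new second matching avoids both vertices. For the second inequality, add the edge $uv$.

By transitivity on each colour class, and because every matching misses equally many vertices of each colour, $Z_u=Z_v$ and $Z'=2nZ_u$. Hence $Z'\le2nZ$, and
$$\log Z(0)\ge\log Z(t)-2nt.$$

Choose a fundamental domain $D$ from the lattice points of a Voronoi cell of $\Gamma$. These cells are convex with inradius tending to infinity, so the sets $D$ form a Følner sequence. A pattern of $\Omega_A$ on $D$ gives a matching of $G/\Gamma$ by keeping the edges at those $x\in D$ with $x+A\subset D$. This leaves $o(n)$ vertices uncovered and is at most $e^{o(n)}$-to-one. So $\log Z(t)\ge nh(\Omega_A)-o(n)$ for each fixed $t>0$. Letting $t\to0$ gives
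$$\liminf\tfrac1n\log Z(0)\ge h(\Omega_A).$$

Let $\mu_\Gamma$ be uniform on $\mathrm{Fix}_\Gamma(\Omega_A)$. Once $\Lambda_k$ embeds in $\mathbb Z^d/\Gamma$, Shearer's inequality gives
$$\tfrac1n\log Z(0)\le H(\mu_\Gamma|_{\Lambda_k})/|\Lambda_k|.$$
This proves the matching upper bound. It also shows that every weak limit of $\mu_\Gamma$ has maximal entropy, and so equals $\mu_A$. ∎

## 8. Proof of Theorem B

### Existence

The maximum of $h(\mu)+\int\log w(\omega_0)\,d\mu$ over measures of a given slope is attained and is concave in the slope. It has a supporting affine function at $s$. Replacing $w(a)$ by $w(a)e^{\theta\cdot a}$ does not change the Gibbs measures, because finite modifications preserve total displacement. So we may assume that some equilibrium state has slope $s$.

We claim that the set of slopes of *ergodic* equilibrium states is closed under midpoints. The argument is the chain swapping of [CSW].

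Take two such states, with slopes $s_1,s_2$. Let $(M,N)$ be drawn from a typical ergodic component of their product, which is an equilibrium state on $\Omega^2$. Put $\tau=\pi_N^{-1}\pi_M$. Shifting the pair by $\tau(0)$ preserves its law, since $\tau$ is an equivariant permutation. By Birkhoff's theorem, the drift
$$v(x)=\lim_{k\to\pm\infty}(\tau^kx-x)/k$$
exists and is constant on components. Since $\tau(0)=\omega^M_0-\omega^N_{\tau(0)}$,
$$\mathbb E\big[(\omega^M_0-\omega^N_0)1_{v(0)=0}\big]=\mathbb E\big[\tau(0)1_{v(0)=0}\big]=0. \tag{8.1}$$

Swap each component with nonzero drift independently with probability $1/2$, obtaining $(M',N')$. These components are infinite, so the old and new pairs on $\Lambda_n$ determine each other up to $O(n^{d-1})$ bits. Hence the new pair, and therefore $M'$, has an equilibrium law.

Given $(M,N)$, the mean of the average displacement of $M'$ over $\Lambda_n$ tends to $(s_1+s_2)/2$, by (8.1). The expected conditional variance is at most
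$$Cn^{-d}\,\mathbb E\big[1_{v(0)\ne0}\,|\{k:\tau^k(0)\in\Lambda_{2n}\}|\big].$$
When $v(0)\neq0$, the cardinality is almost surely $O(n)$ and is at most $|\Lambda_{2n}|$. So the variance tends to zero by bounded convergence. Thus almost every ergodic component of the law of $M'$ has slope $(s_1+s_2)/2$, proving the claim.

Since $s$ lies in the closed convex hull of these slopes, one of them is interior. By Theorem C there is a unique equilibrium state $\nu$. It has slope $s$, full support and trivial tail.

### Uniqueness

We need the following version of the patching theorem of [CSW].

**Lemma 10.** *Let $M,N$ be flat with the same interior slope, and let $0<\lambda<1$. For all large $n$, some perfect matching agrees with $N$ on $\Lambda_{\lambda n}$ and with $M$ off $\Lambda_n$.*

*Proof.* We must match the black set $X=\Lambda_n\setminus\Lambda_{\lambda n}$ to the white set $Y=\pi_M\Lambda_n\setminus\pi_N\Lambda_{\lambda n}$. These sets have equal size.

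Augment the edges of $M$ between $X$ and $Y$ to a maximum matching $K$ between these sets. Its uncovered vertices lie within bounded distance of the boundary of $\Lambda_{\lambda n}$. Suppose there are some, and let $S\subset X$ be the set reachable by alternating paths from an uncovered black vertex. Then $K$ matches $(S+A)\cap Y$ into $S$, and
$$|(S+A)\cap Y|<|S|. \tag{8.2}$$

Put $\lambda'=(1+\lambda)/2$. Choose smooth $\psi_N,\psi_M$ with values in $[0,1]$ such that:

- $\psi_N=1$ near $\{|t|\le\lambda\}$, with support in $\{|t|<\lambda'\}$;
- $\psi_M=1$ near $\{|t|\ge1\}$, with support in $\{|t|>\lambda'\}$.

Put $\psi_0=1-\psi_M-\psi_N$. Give the edge from black $x$ to white $y$ the mass
$$\psi_M(y/n)1_{y=\pi_Mx}+\psi_N(y/n)1_{y=\pi_Nx}+\psi_0(y/n)p_{y-x}.$$
For large $n$, every edge of positive mass from $X$ ends in $Y$. The total mass at a white vertex is $1$. At black $x$ it is $1+\Delta^M(x)+\Delta^N(x)$, where $\Delta^M$ is the function $\Delta_\chi$ of §3 for $\pi_M$ and $\chi=\psi_M(\cdot/n)$, and similarly for $N$.

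Counting the mass leaving $S$ and using (8.2) gives
$$p_*\sum_{y\in\partial S}\psi_0(y/n)\le-\sum_{x\in S}\big(\Delta^M(x)+\Delta^N(x)\big).$$
By (U), the right side is $O(n^{d-1})$. Since $\psi_0>0$ wherever $\nabla\psi_M$ or $\nabla\psi_N$ is nonzero, a second application of (U) makes it $o(n^{d-1})$.

Now (L′), applied to $K$, shows that $\partial S$ misses a shell $\big||y|-\lambda'n\big|\le2\delta n$, for a fixed small $\delta>0$. Since $d\ge2$, the shell of half this width is connected, so $S$ either avoids it or contains it.

In the first case, $\pi_N$ on the inside and $\pi_M$ on the outside inject $S$ into $(S+A)\cap Y$. In the second, their inverses inject $Y\setminus(S+A)$ into $X\setminus S$. Both contradict (8.2). ∎

Let $\mu$ be an ergodic Gibbs measure of slope $s$. Let $Z_n(M)$ be the partition function in $\Lambda_n$ with boundary condition $M$.

For flat $M$, Lemma 10 shows that the patterns on $\Lambda_{\lambda n}$ compatible with this boundary condition have $\nu$-measure tending to one. By the Shannon–McMillan and ergodic theorems, their total weight is at least $\exp\big((\mathsf P-o(1))|\Lambda_{\lambda n}|\big)$. Letting $\lambda\to1$ gives
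$$\liminf_n|\Lambda_n|^{-1}\log Z_n(M)\ge\mathsf P.$$

The Gibbs property gives
$$\int\log Z_n\,d\mu=H_\mu(\omega_{\Lambda_n}\mid\omega_{\Lambda_n^c})+|\Lambda_n|\int\log w(\omega_0)\,d\mu .$$
Conditioning decreases entropy, so Fatou's lemma shows that $\mu$ is an equilibrium state. Hence $\mu=\nu$. ∎
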